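# Gromov's Euler characteristic conjecture for Haken manifolds and special groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that a closed aspherical manifold with zero simplicial volume has zero Euler characteristic. We prove this in every dimension for Haken manifolds and for manifolds produced by the reflection group trick. We determine exactly which Davis manifolds have positive simplicial volume. For virtually compact special groups we prove a converse to Gromov's amenable reduction, and deduce the stronger $L^2$-form of the conjecture.

## 1. Introduction

Homology has real coefficients, and $\|\cdot\|$ is the simplicial seminorm. Manifolds are oriented, and smooth or PL.

Alpert and Katz [AK] bound the number of maximally tangent trajectories of a traversing flow from below by a simplicial norm. Alpert [Al] does the same for broken Morse trajectories. Their tool is Gromov's amenable reduction, which discards the parts of a cycle that run along strata with amenable fundamental group. Two questions lie behind such results. When is the lower bound nonzero? Is amenable reduction the only reason a simplicial norm can vanish? The central conjecture on the first question is the following.

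**Conjecture** (Gromov [G2, p. 232]; see also [Lü, Chapter 14]). If $M$ is closed and aspherical and $\|M\|=0$, then $\chi(M)=0$. More strongly, all $L^2$-Betti numbers of $M$ vanish.

**Previous results.** The conjecture is vacuous when positivity is known, for example for hyperbolic groups [Min]. It holds when $M$ has an amenable cover of multiplicity at most $\dim M$ [S]. The Euler characteristic statement is known for:

- affine manifolds, by Sullivan and Smillie (see the survey [LMR]);
- nonpositively curved Riemannian $4$-manifolds, by Kim and Wan [KW];
- convex projective manifolds, and more generally manifolds with an immersed straightening, by Bucher, Francaviglia and Rago [BFR].

Milizia [Mil] posed the problem of characterizing the flag spheres $L$ whose Davis manifold $M_L$ has positive simplicial volume, and solved it for $\dim M_L=3$. Lai and Wan [LW] study dimension four and prove positivity for his twelve-vertex test case.

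**New results.**

**Theorem A.** *Let $M$ be a closed Haken manifold of any dimension, or a manifold obtained by the reflection group trick from any compact aspherical manifold with boundary. More generally, let $M$ have a complete hierarchy (§2). If $\|M\|=0$, then $\chi(M)=0$.*

There is no curvature assumption. The fundamental groups covered by Theorem A contain every group with a finite classifying space as a subgroup.

For a flag complex $L$, define a larger complex $\widehat L$ on the same vertices:

> A finite set of vertices is a simplex of $\widehat L$ if each of its members is non-adjacent in $L$ to at most one other member.

If $L$ is a square, $\widehat L$ is a tetrahedron. If $L$ is a pentagon, $\widehat L$ is a Möbius band.

**Theorem B.** *Let $L$ be a flag PL triangulation of $S^{n-1}$, with $n\ge2$. Then $\|M_L\|>0$ if and only if $[L]\neq0$ in $H_{n-1}(\widehat L)$.*

So positivity is decided by finite linear algebra in every dimension.

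For a nonempty set $\mathcal S$, let $C(\mathcal S)=\mathbb R[\mathcal S^{*+1}]$ with the usual boundary. This is a resolution of $\mathbb R$. An action of a group $\Gamma$ on $\mathcal S$ therefore gives a canonical map $H_*(\Gamma)\to H_*(C(\mathcal S)_\Gamma)$. Call a class **flat-null** if it dies under this map for some $\mathcal S$ with virtually abelian stabilizers. Amenable reduction shows that flat-null classes have norm zero.

**Theorem C.** *Let $\Gamma$ be virtually compact special. A class in $H_*(\Gamma)$ has norm zero if and only if it is flat-null. If $M$ is a closed aspherical manifold with fundamental group $\Gamma$ and $\|M\|=0$, then all $L^2$-Betti numbers of $M$ vanish.*

We do not prove the conjecture for arbitrary aspherical manifolds, and we do not obtain an inequality $|\chi(M)|\le C_n\|M\|$.

**Sources of ideas.** Cutting a cycle and discarding its product regions goes back to Agol's volume bound for Haken $3$-manifolds [Ag]. The aligned chains of Bucher and Monod [BM] are related. The use of the orbifold Euler characteristic along a hierarchy comes from [DE]. Section 5 draws on the idea of canonical representatives [RS], on Brooks's counting quasimorphisms, and on the "latest appearance record" of automata theory.

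## 2. Cutting along a hierarchy is a bounded operation

A *facet* of a manifold with corners is a connected face of codimension one. Call a manifold with corners **good** if the universal cover $W$ of each component satisfies two conditions:

1. $W$ and all nonempty intersections of its facets are contractible.
2. Pairwise intersecting facets of $W$ have a common point.

The nerve $L_W$ of the facets is then a flag complex. For $\rho\in L_W$, let $W_\rho$ be the corresponding intersection, with $W_\emptyset=W$.

A **hierarchy** for a closed connected $n$-manifold $M$ is a sequence $M=N_0,N_1,\dots,N_k$ of compact good manifolds. Each $N_{j+1}$ is obtained by cutting $N_j$ along a two-sided, properly embedded hypersurface transverse to all faces. The hierarchy is **complete** if every component of $N_k$ has nonempty boundary and contractible facets. The components themselves need not be contractible.

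The Haken manifolds of [FR] and the generalized Haken manifolds of [DE] have complete hierarchies. Their faces are aspherical, and usefulness of their boundary patterns gives the remaining conditions.

The reflection group trick [D] starts with a compact aspherical $N$ and a flag PL triangulation of $\partial N$ with $k$ vertices. With the dual cells as facets, $N$ is good. Doubling successively along the copies of each facet produces $M=((\mathbb Z/2)^k\times N)/\!\sim$. Doubling preserves goodness, by Helly's property for subtrees and the adjacency argument in Lemma 1 below. Reversing the doublings gives a complete hierarchy. When $N$ is a ball with boundary triangulation $L$, the result is the Davis manifold $M_L$. Other finite manifold covers of the reflection orbifold are commensurable with $M$, so Theorem A applies to them too.

### 2.1. Trees of pieces

Fix a hierarchy, and put $X=\widetilde M$ and $\Gamma=\pi_1M$. Cutting $X$ along the lifts of the first $j$ hypersurfaces gives the *pieces of level $j$*. Facets of good manifolds are $\pi_1$-injective. By induction and Bass–Serre theory, the pieces are therefore universal covers of components of $N_j$.

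Each piece $W$ is a union of pieces $w$ of the next level, arranged in a tree $T_W$. The *new* facets of $w$ correspond to the edges of $T_W$ at $w$. Its other facets are *old*.

Let $e$ be a facet of $W$. The dual graph of the induced decomposition of $e$ is connected. Its map to $T_W$ is locally injective, because two facets of $w$ have connected intersection. So it embeds as a subtree $T_e$, and $e\cap w$ is a single facet of $w$ for each $w\in T_e$. Define
$$\pi_w(e)=\begin{cases}e\cap w&\text{if }w\in T_e,\\ \text{the edge at $w$ pointing toward }T_e&\text{otherwise.}\end{cases}$$

**Lemma 1.** *The map $\pi_w$ is simplicial both as a map $L_W\to L_w$ and as a map $\widehat L_W\to\widehat L_w$.*

*Proof.* Suppose $e\cap e'\ne\emptyset$, so that $T_e\cap T_{e'}\ne\emptyset$. If neither subtree contains $w$, the two images coincide. If only $T_e$ contains $w$, then it contains the edge $\pi_w(e')$, so the images meet.

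Suppose both contain $w$. Start at a piece where $e$ and $e'$ meet, and walk toward $w$ inside $T_e\cap T_{e'}$. At each step, $e$, $e'$ and the next new facet meet pairwise, so they have a common point. Hence $e$ and $e'$ meet in $w$.

Thus adjacent vertices have equal or adjacent images. This implies both assertions. ∎

### 2.2. The cutting map

For a simplicial complex $L$, let $K(L)$ be its augmented oriented chain complex, **graded by the number of vertices**. We use exterior notation, with the empty simplex in degree zero.

Triangulate $M$ compatibly with the hierarchy and order its vertices. Let $\Omega$ be the vertex set of $X$. The simplicial chains of $X$ then lie in $C(\Omega)$. Put
$$\mathcal K_j=\Big(\bigoplus_{W\text{ of level }j}K(\widehat L_W)\otimes C(\Omega)\Big)_\Gamma,$$
with the quotient $\ell^1$-norm. In $\mathcal K_0=C(\Omega)_\Gamma$, the class $[M]$ has seminorm $\|M\|$.

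Let $\mathcal M_j\subset\mathcal K_j$ be the subcomplex spanned by the elements $\rho\otimes c$ with $\rho\in L_W$ and $c$ a simplex of $W_\rho$. This is the Mayer–Vietoris complex of the pair $(N_j,\partial N_j)$. A *fundamental cycle* is an $n$-cycle of $\mathcal M_j$ whose part with $\rho=\emptyset$ is the sum of the oriented $n$-simplices.

**Proposition 2.** *There is a chain map $\Theta:\mathcal K_j\to\mathcal K_{j+1}$, bounded in each degree, that sends every fundamental cycle to a cycle homologous to a fundamental cycle.*

*Proof.* Choose vertices $t_W(x)\in T_W$ for $x\in\Omega$, equivariantly in $(W,x)$, so that $x\in t_W(x)$ whenever $x\in W$. This is possible because $\Gamma$ acts freely on $\Omega$. We write $\pi_w$ also for $\pi_w\otimes\mathrm{id}$.

Consider a basis element $b=\rho\otimes(x_0,\dots,x_d)$ belonging to $W$. If $w\ne t_W(x_i)$, let $f_i$ be the edge at $w$ pointing toward $t_W(x_i)$. Call $b$ *trivial at $w$* if all the $f_i$ are defined and
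$$\sigma_w(b)=\pi_w(\rho)\cup\{f_0,\dots,f_d\}$$
is a simplex of $\widehat L_w$. These elements span a subcomplex.

*Step 1: $b$ is trivial at all but boundedly many $w$.* Consider the $m=|\rho|+d+1$ subtrees $T_e$ for $e\in\rho$ and $\{t_W(x_i)\}$ for $0\le i\le d$. Exclude the following vertices:

- the vertices $t_W(x_i)$;
- for each ordered pair of disjoint subtrees in the list, the vertex of the first nearest to the second;
- every vertex from which three of the subtrees lie in three different directions.

Each triple determines at most one vertex of the last kind. So we have excluded at most $m+m^2+m^3$ vertices.

At any other $w$, the set $\sigma_w(b)$ contains at most two new facets, and each is adjacent to every old facet in the set. The old facets form a simplex of $\widehat L_w$ by Lemma 1. Hence $b$ is trivial at $w$.

*Step 2: definition of $\Theta$.* Set $h_w(b)=0$ if $b$ is not trivial at $w$. Otherwise define recursively
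$$h_w(b)=f_0\wedge(\pi_wb-h_w\partial b),$$
where the cone is taken in the first tensor factor, inside the simplex $\sigma_w(b)$. The identity $\partial(f\wedge a)+f\wedge\partial a=a$ shows by induction that $\partial h_w+h_w\partial=\pi_w$ on trivial elements.

The chain map
$$\theta_w=\pi_w-\partial h_w-h_w\partial$$
therefore vanishes on them, and its norm is bounded in terms of the degree alone. By Step 1, $\Theta=\sum_w\theta_w$ is a bounded equivariant chain map.

*Step 3: fundamental cycles.* Let $\rho\otimes c$ be a generator of the Mayer–Vietoris complex of $W$. If $c\subset w$, put $h'_w(\rho\otimes c)=0$. Otherwise $c$ lies in a piece beyond a unique new facet $f$ of $w$, and we put
$$h'_w(\rho\otimes c)=(f\wedge\pi_w\rho)\otimes c .$$
This makes sense: for each $e\in\rho$ the subtree $T_e$ has a vertex beyond $f$, so $\pi_w(e)$ equals or meets $f$.

If $c$ is disjoint from $w$, every $f_i$ equals $f$, and the recursion gives $h_w=h'_w$ on $\rho\otimes c$. So $\sum_w(h_w-h'_w)$ is a finite sum on each generator. Consequently $\Theta|_{\mathcal M_j}$ is chain homotopic to $\Theta'=\sum_w\theta'_w$, where $\theta'_w=\pi_w-\partial h'_w-h'_w\partial$.

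If $c\subset w$, then $\theta'_w(\rho\otimes c)=\pi_w\rho\otimes c$. Otherwise the cone identity gives
$$\theta'_w(\rho\otimes c)=\sum\pm(f\wedge\pi_w\rho)\otimes c',$$
summed over the codimension-one faces $c'$ of $c$ that lie in $w$. These faces lie in $f\cap W_\rho$. Thus $\Theta'$ maps $\mathcal M_j$ into $\mathcal M_{j+1}$, and it sends fundamental cycles to fundamental cycles. ∎

Now let $N$ be a component of $N_k$ with nonempty boundary and contractible facets. Let $W$ be a piece covering it, and put $G=\pi_1N$ and $L=L_W$. The facets of $W$ are compact. So $L$ is locally finite, and the torsion-free group $G$ acts on it freely and cocompactly. The nerve equivalence $\partial N\simeq L/G$ carries $[\partial N]$ to a class $\lambda\in H_n(K(L)_G)$.

**Corollary 3.** *Suppose $n\ge3$ or $G=1$. If $\|M\|=0$, then $\lambda$ dies in $H_n(K(\widehat L)_G)$.*

*Proof.* By Proposition 2, some fundamental cycle of $\mathcal K_k$ represents a class of seminorm zero. Project it to the summand belonging to $N$ and apply the augmentation $C(\Omega)\to\mathbb R$. By the Mayer–Vietoris description of the nerve equivalence, the result represents $\pm\lambda$. Hence $\lambda$ has seminorm zero in $K(\widehat L)_G$.

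A simplex of $\widehat L$ with at least three vertices has diameter at most two in $L$. So $K_n(\widehat L)_G$ is finite-dimensional, and a class of seminorm zero is zero. ∎

## 3. Proof of Theorem A

For a triangulated manifold with corners $N$, put
$$\chi^{\rm orb}(N)=\sum_c(-1)^{\dim c}\,2^{-\nu(c)},$$
where $\nu(c)$ is the number of facets containing the simplex $c$. A cut doubles each simplex of the hypersurface and halves its weight. Hence $\chi(M)=\chi^{\rm orb}(N_k)$.

Theorem A is classical for $n\le2$. For $n\ge3$ it follows from Corollary 3 and the next proposition, whose notation is that of Corollary 3.

**Proposition 4.** *If $\lambda$ dies in $H_n(K(\widehat L)_G)$, then $\chi^{\rm orb}(N)=0$.*

*Proof.* Let $E$ be the deleted join of $L$. It has two vertices $e^+,e^-$ for each vertex $e$ of $L$. Its simplices are the sets $\alpha^+\cup\beta^-$ with $\alpha,\beta\in L$ disjoint.

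*Step 1: an averaging map.* Every simplex of $\widehat L$ splits uniquely into non-adjacent pairs and singletons. Define
$$\mu(e)=\tfrac12(e^++e^-),\qquad \mu(e\wedge f)=\tfrac12(e^+\wedge f^-+e^-\wedge f^+)$$
on singletons and non-adjacent pairs respectively, and extend by wedge products. Every resulting term is a simplex of $E$, because $L$ is flag. Since $\partial\mu(e\wedge f)=\mu(f)-\mu(e)$, we obtain a $G$-equivariant chain map $\mu:K(\widehat L)\to K(E)$.

For a set $I$ of facets of $N$, define $\iota_I:L\to E$ by sending $e$ to $e^-$ if it covers a member of $I$, and to $e^+$ otherwise. Intersecting facets of $W$ come from different cuts, so they cover different facets of $N$. Therefore $\mu|_{K(L)}$ is the average of $(\iota_I)_*$ over all $I$. The hypothesis gives
$$\operatorname*{avg}_I\,(\iota_I)_*\lambda=0\quad\text{in }H_{n-1}(E/G).\tag{1}$$

*Step 2: a configuration space.* Let $\mathrm{Conf}=(W\times W\setminus\text{diagonal})/G$. Up to homotopy, this is a bundle over the interior of $N$ whose fibre, the punctured interior of $W$, has the homology of $S^{n-1}$. Since $H_n(N)=0$, the Gysin sequence shows that the fibre class $\varphi\in H_{n-1}(\mathrm{Conf})$ is nonzero.

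Choose collars of the facets of $N$ that are products at the corners. Their lifts give coordinates $s_e:W\to[0,1]$, equal to $1$ exactly on $e$ and to $0$ outside its collar. Put
$$U(e^+)=\{(y,y'):s_e(y)=1,\ s_e(y')=0\},$$
and define $U(e^-)$ by interchanging $y$ and $y'$.

These sets avoid the diagonal, and their nerve is $E$. The intersection corresponding to $\alpha^+\cup\beta^-$ is $W_\alpha\times W_\beta$ with some collars removed, so it is contractible. The nerve lemma gives a map $E/G\to\mathrm{Conf}$.

*Step 3: the index.* Let $r_I:W\to W$ set to zero the collar coordinates of the facets over $I$. The map
$$(r_I,r_{I^c}):\partial W\to W\times W$$
sends each facet $e$ into $U(\iota_Ie)$. By naturality of the nerve equivalence, it carries $[\partial N]$ to the image of $(\iota_I)_*\lambda$ in $H_{n-1}(\mathrm{Conf})$.

This pair of maps represents a vector field that points inward along the union $\partial_IN$ of the facets in $I$, and outward along the other facets. Its boundary class is its total index times $\varphi$. By Morse's form of the Poincaré–Hopf theorem [Mo], that index is
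$$\chi(N)-\chi(\partial_IN).$$
In the PL category, the same formula is the Lefschetz–Hopf theorem for the pair $(N,\partial_IN)$.

Since $\varphi\ne0$, equation (1) says that these indices average to zero. For a uniformly random $I$, a simplex $c$ fails to lie in $\partial_IN$ with probability $2^{-\nu(c)}$. So the average is $\chi^{\rm orb}(N)$. ∎

The proof gives a local statement. For $n\ge3$, a single such component $N$ with $\chi^{\rm orb}(N)\ne0$ forces $\|M\|>0$, even if $\chi(M)=0$ or the hierarchy is incomplete elsewhere.

## 4. Flat-null classes and Theorem B

**Lemma 5.** *Flat-null classes have norm zero. If $M$ is closed and aspherical and $[M]$ is flat-null, then all $L^2$-Betti numbers of $M$ vanish.*

*Proof.* Let $\mathcal S$ witness that the class is flat-null. We may enlarge $\mathcal S$ to contain the free orbit $\Gamma$. Since the stabilizers are amenable, there is an equivariant map from $\mathcal S$ to the means on $\Gamma$ that extends the point masses. Integrating one variable at a time, in a fixed order, extends every bounded invariant cocycle from $\Gamma$ to $\mathcal S$. So all bounded cocycles vanish on the class, and its norm is zero by Gromov's duality principle [G1].

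For the second assertion, let $\mathcal U$ be the algebra of operators affiliated with the von Neumann algebra of $\Gamma=\pi_1M$. The $L^2$-Betti numbers are the dimensions of $H_*(\Gamma;\mathcal U)$ [Lü, Chapter 8]. The group $\Gamma$ is torsion-free, so $1-g$ is invertible in $\mathcal U$ for every $g\ne1$.

A central element acts trivially on homology and cohomology. Hence $H_*(H;\mathcal U)=H^*(H;\mathcal U)=0$ for every nontrivial abelian subgroup $H$, and then for every nontrivial virtually abelian one. By Shapiro's lemma, the resolution $C(\mathcal S)$ computes both $H_*(\Gamma;\mathcal U)$ and $H^*(\Gamma;\mathcal U)$.

The Alexander–Whitney formula defines cap products on $C(\mathcal S)$, compatibly with $C(\Gamma)\subset C(\mathcal S)$. Since $[M]$ bounds in $C(\mathcal S)_\Gamma$, the map
$$\cap[M]:H^{n-i}(\Gamma;\mathcal U)\to H_i(\Gamma;\mathcal U)$$
is zero. By Poincaré duality it is also an isomorphism, so both groups vanish. ∎

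For a group $G$, let $\mathcal S(G)$ be the set of left cosets of its virtually abelian subgroups. If $G_1,G_2\le G$ commute, multiplication of cosets and the shuffle map give a product
$$C(\mathcal S(G_1))\otimes C(\mathcal S(G_2))\to C(\mathcal S(G_1G_2)).\tag{2}$$
It is an equivariant chain map, and it is associative, unital and graded commutative.

**Proof of Theorem B.** If $\|M_L\|=0$, then $[L]$ dies in $\widehat L$ by Corollary 3.

For the converse, let $\Pi$ be the right-angled Coxeter group of $L$. Let $\overline C$ be the quotient of $C(\mathcal S(\Pi))$ by the relations $ec=-c$, for all generators $e$ and chains $c$. A tuple fixed by a generator is zero in $\overline C$. For a vertex $e$ and a non-adjacent pair $e,f$, put
$$a(e)=(\langle e\rangle,1),\qquad a(e\wedge f)=(\langle e,f\rangle,\langle f\rangle,1)-(\langle e,f\rangle,\langle e\rangle,1).$$
Here $\langle e,f\rangle$ is infinite dihedral, hence virtually abelian.

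Modulo tuples fixed by $e$ or $f$, we have $\partial a(e)=(1)$ and $\partial a(e\wedge f)=a(f)-a(e)$. Extending by the product (2) therefore gives a chain map $a:K(\widehat L)\to\overline C$.

The Davis complex is the order complex of the cosets of finite special subgroups of $\Pi$, and $a([L])$ is the fundamental chain of its basic chamber. Let $\Gamma=\pi_1M_L\le\Pi$. The signed transfer
$$\overline C\to C(\mathcal S(\Pi))_\Gamma,\qquad c\mapsto\sum_{g\in\Gamma\backslash\Pi}(-1)^{|g|}gc,$$
sends this chain to a cycle representing the image of $[M_L]$. So if $[L]$ dies in $\widehat L$, then $[M_L]$ is flat-null, and Lemma 5 gives $\|M_L\|=0$. ∎

## 5. Proof of Theorem C

By Lemma 5, it remains to show that classes of norm zero are flat-null.

Homomorphisms preserve norm zero. They also preserve flat-nullity, since one can induce the set $\mathcal S$. So the desired implication passes to retracts and, by transfer, to finite-index overgroups. A compact special group is a retract of a finite-index subgroup of a finitely generated right-angled Artin group [HW].

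We may therefore assume that $\Gamma$ is normal of finite index in a right-angled Artin group $A=A_\Lambda$. Let $V$ be the vertex set of the graph $\Lambda$, let $F$ be the free group on $V$, and put $Q=A/\Gamma$. For $S\subset V$, write $F_S,A_S,Q_S$ for the subgroups generated by $S$.

**Proposition 6.** *The canonical map $C(A)_\Gamma\to C(\mathcal S(A))_\Gamma$ is chain homotopic to a map $\Phi$ that takes only finitely many values on the simplices of each dimension.*

This implies Theorem C. Suppose that cycles $z_i$ represent $\alpha$ and that their norms tend to zero. The cycles $\Phi(z_i)$ then tend to zero in a finite-dimensional space. They all represent the image of $\alpha$, so that image is zero.

To prove Proposition 6, we replace each simplex by boundedly many products of paths (§§5.1–5.2). We then remove loops from the paths (§5.3).

### 5.1. Geodesics that almost agree

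We use the standard description of geodesics in the CAT(0) cube complex of $A$. The hyperplanes separating $x$ from $y$, oriented toward $y$, are partially ordered by nesting and labelled by $V^{\pm1}$. Geodesic edge paths from $x$ to $y$ correspond to linear extensions of this order.

Call two labels *dependent* if their generators are equal or non-adjacent. Elements with dependent labels are comparable, and these comparisons generate the order. A finite labelled poset with this property is a *heap*. An order-convex subset of a heap is again a heap.

Fix an ordering of $V$. We define a canonical linear extension of every heap $P$. Let $v$ be the first generator that occurs, and let $h_1<\dots<h_p$ be the elements labelled $v^{\pm1}$. They determine gaps numbered $0,\dots,p$. Every other element $k$ has a *range* of possible gaps,
$$R(k)=\big[\,\#\{i:h_i<k\},\ \ p-\#\{i:h_i>k\}\,\big].$$
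Put $k$ in the gap at the midpoint of its range. If the midpoint is $j-\frac12$, use gap $j$ when $h_j$ has label $v$, and gap $j-1$ when it has label $v^{-1}$.

This assignment is monotone, so the set $P_i$ placed in gap $i$ is order-convex. Order each $P_i$ recursively. The construction commutes with reversing the heap and inverting its labels.

**Lemma 7.** *If $E\subset P$ is order-convex, then all but boundedly many elements of $E$ have the same successor in the canonical orders of $E$ and $P$. The same holds for predecessors. The bound depends only on $|V|$.*

*Proof.* First we show that **the elements incomparable with a given $h_j$ have boundedly many ranges.** For $i\ge j$, let $S_i$ be the set of generators occurring in the poset interval $[h_j,h_i]$. Let $k$ be incomparable with $h_j$. We claim that $k<h_i$ if and only if some $k'\ge k$, also incomparable with $h_j$, has a label dependent on a member of $S_i$.

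If $k<h_i$, take an increasing chain of dependent steps from $k$ to $h_i$, and let $k'$ be the term just before the first term $\ge h_j$. Conversely, such a $k'$ is comparable with some $l\in[h_j,h_i]$. Since $l<k'$ is impossible, we get $k\le k'<l\le h_i$.

The increasing sequence $S_i$ takes at most $|V|$ values. So the upper endpoint of $R(k)$ takes at most $|V|+1$ values. The lower endpoint is symmetric.

Now induct on the number of generators occurring in $P$. By convexity, the $h_i$ that lie in $E$ are $h_{a+1},\dots,h_b$ for some $a,b$, and the range of every other element of $E$ meets $[a,b]$. If $E$ contains no $h_i$, convexity shows that the ranges of its elements meet pairwise, and we take $a=b$ in their intersection. Number the gaps of $E$ by $a,\dots,b$, so that ranges in $E$ are $R(k)\cap[a,b]$.

Call an element not labelled $v^{\pm1}$ *exceptional* if it is incomparable with one of $h_a,h_{a+1},h_b,h_{b+1}$ (where these exist). A non-exceptional element of $E$ has the same gap in $E$ as in $P$. A non-exceptional element of $P$ whose gap is strictly between $a$ and $b$ lies between $h_{a+1}$ and $h_b$, so it belongs to $E$. Exceptional elements occupy boundedly many gaps, in both $P$ and $E$.

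Hence, for all but boundedly many $i$, the whole string $h_i,E_i,h_{i+1}$ is the same in both orders. The elements of the remaining gaps fall into boundedly many sets $E_i\cap P_{i'}$. Each such set is convex in both $E_i$ and $P_{i'}$, which involve fewer generators. Apply the induction hypothesis to both inclusions, and discard the last element of each set. This proves the claim for successors, and reversal gives it for predecessors. ∎

We obtain $A$-equivariant *canonical geodesics*. For two of them, the hyperplanes that both cross in the same direction form a convex subset of both heaps. So do the hyperplanes crossed in opposite directions, after reversing one path. Lemma 7 therefore gives:

> **(∗)** All but boundedly many of the hyperplanes common to two canonical geodesics have the same oriented neighbours along both, up to reversal.

### 5.2. Products of paths

Let $\mathrm{Bar}$ be the normalized bar resolution of $F$. The *support* of a basis element $[w_1|\cdots|w_d]$ is the set of generators occurring in the reduced words $w_i$. Two subsets of $V$ are *joined* if every vertex of one is adjacent to every vertex of the other.

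Let $\mathcal B(\Lambda)$ be the free $\mathbb R[A]$-module on the graded commutative products $b_1\cdots b_r$, $r\ge0$, of bars of positive degree with pairwise joined supports. Its differential is given by the bar differential and the Leibniz rule, with the empty bar $[\,]$ as unit.

A *multiplicative complex* is a complex $D$ of $\mathbb R[A]$-modules with an increasing family of $A_S$-invariant subcomplexes $D(S)$, and compatible products
$$D(S)\otimes D(S')\to D(S\cup S')$$
for joined $S,S'$. The products must be equivariant chain maps, and be unital, associative and graded commutative. The complex $\mathcal B(\Lambda)$ is an example. By (2), so are $C(\mathcal S(A))$ and $C(\mathcal S(A))_\Gamma$, where $D(S)$ comes from the cosets contained in $A_S$.

Call an $F$-equivariant map $u:\mathrm{Bar}\to D$ *local* if $u(b)\in D(\operatorname{supp}b)$ for every bar $b$. A local chain map with $u[\,]=1$ extends to an equivariant chain map
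$$\bar u:\mathcal B(\Lambda)\to D,\qquad \bar u(b_1\cdots b_r)=u(b_1)\cdots u(b_r).$$

**Lemma 8.** *If $u_1-u_0=\partial k+k\partial$, where $k$ is local and $k[\,]=0$, then $\bar u_0$ and $\bar u_1$ are equivariantly chain homotopic. Moreover, $\mathcal B(\Lambda)$ is a resolution of $\mathbb R$.*

*Proof.* Let $\mathbb R[t,dt]$ be the algebra of polynomial forms on $[0,1]$, with $dt$ in degree $-1$. Then $(1-t)u_0+tu_1+dt\,k$ is a local chain map into the multiplicative complex $\mathbb R[t,dt]\otimes D$. Extend it to $\mathcal B(\Lambda)$ and integrate over $[0,1]$. This gives the homotopy.

Next, let $p$ be the crossed homomorphism with $p(v)=[v]$, so that $p(ww')=p(w)+wp(w')$. Consider the chain endomorphism of $\mathrm{Bar}$ that fixes $[\,]$, sends $[w]$ to $p(w)$, and vanishes in higher degrees. Since the bar resolution of every $F_S$ is acyclic, induction on degree gives a local homotopy from it to the identity, zero on $[\,]$.

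So the identity of $\mathcal B(\Lambda)$ is homotopic to a map into the subcomplex generated by the products $[v_1]\cdots[v_r]$ with $v_i\in V$. This subcomplex is the cellular chain complex of the contractible cube complex of $A$. ∎

**Lemma 9.** *There is an equivariant, augmentation-preserving chain map $s:C(A)\to\mathcal B(\Lambda)$ that sends each $d$-simplex to a combination of boundedly many translates of basis elements. The coefficients lie in a finite set depending only on $d$ and $\Lambda$.*

*Proof.* For $\sigma=(x_0,\dots,x_d)$, take the canonical geodesics $\gamma_{ij}$ from $x_i$ to $x_j$, for $i<j$. Call a consecutive pair of oriented hyperplanes on one of them *stable* if every $\gamma_{ij}$ that crosses either hyperplane contains that pair or its reverse. Cut the paths at all unstable pairs, and call the resulting strings *blocks*. By (∗), there are boundedly many blocks. Any two are equal, reverse to each other, or disjoint.

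Let $\Lambda_\sigma$ be the graph whose vertices are the blocks up to reversal. Two are adjacent when every hyperplane of one crosses every hyperplane of the other. Number and orient the blocks by first appearance. Each $\gamma_{ij}$ spells a word $w_{ij}$ of bounded length in the blocks. We claim that
$$w_{ij}w_{jl}=w_{il}\quad\text{in }A_{\Lambda_\sigma}.\tag{3}$$

The loop around the triangle crosses each block either not at all, or twice in opposite directions. If the occurrences of two blocks interlace, then for each choice of one hyperplane from each block, the loop visits all four quadrants. So interlacing blocks are adjacent in $\Lambda_\sigma$. We can therefore cancel an innermost pair of occurrences and repeat. This proves (3).

Reading the labels of blocks defines a homomorphism of free groups that takes joined supports to joined supports. It induces a chain map $\phi_\sigma:\mathcal B(\Lambda_\sigma)\to\mathcal B(\Lambda)$, which sends basis elements to signed basis elements or to zero.

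For a face $\tau$ of $\sigma$, each $\tau$-block is a string of $\sigma$-blocks. This similarly induces a chain map $\mathcal B(\Lambda_\tau)\to\mathcal B(\Lambda_\sigma)$. Let $\iota_{\tau\sigma}$ be that map followed by translation by $w_{0j}$, where $x_j$ is the first vertex of $\tau$ and $w_{00}=1$. By (3), these maps compose correctly along chains of faces. They also satisfy $x_0\phi_\sigma\iota_{\tau\sigma}=x_j\phi_\tau$.

The *type* of $\sigma$ consists of the graphs, the words $w_{ij}$, and the block substitutions, for $\sigma$ and all its faces. It is $A$-invariant, and there are finitely many types in each dimension. Put $c_\sigma=1$ in dimension zero. By Lemma 8, we can choose inductively $c_\sigma\in\mathcal B_d(\Lambda_\sigma)$, depending only on the type, with
$$\partial c_\sigma=\sum_i(-1)^i\,\iota_{\partial_i\sigma,\sigma}(c_{\partial_i\sigma}).$$
Then $s(\sigma)=x_0\phi_\sigma(c_\sigma)$ has the required properties. ∎

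### 5.3. Removing loops

Put $D=C(\mathcal S(A))_\Gamma$. The group $A$ acts on $D$ through the finite group $Q$. Let $p:F\to D_1$ now be the crossed homomorphism with $p(v)=(1,v)$.

The $A_S$-translates of the $p(v)$ with $v\in S$ are the edges of the Cayley graph of $Q_S$. **Every cycle of this graph bounds in $D(S)$.** Indeed, its cycles are spanned by the $p(w)$ for which $w\in F_S$ maps into $\Gamma$. Such a cycle is homologous to $(1,w)$, which equals $\partial(\langle w\rangle,1,w)$ in $D$.

Write $\approx$ for equality up to an error from a finite set that does not depend on the words involved.

**Lemma 10.** *There is a map $\eta:F\to D_2$ with $\eta(1)=0$ and $\eta(w)\in D(\operatorname{supp}w)$, such that*
$$\partial\eta(w)\approx p(w),\qquad \eta(ww')\approx\eta(w)+w\eta(w').$$

*Proof.* Let $m_S\in D_0$ be the uniform probability measure on $Q_S$. For $S'\subset S$, choose a $1$-chain $\beta(S',S)$ in the Cayley graph of $Q_S$ with boundary $m_{S'}-m_S$. By averaging, make it $Q_{S'}$-invariant. For a list $\ell=(v_1,\dots,v_r)$ of distinct generators, put $S_i=\{v_1,\dots,v_i\}$ and
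$$b(\ell)=\sum_{i=1}^r\beta(S_{i-1},S_i).$$
Then $\partial b(\ell)=(1)-m_{S_r}$.

Let $w=a_1\cdots a_q$ be a reduced word. Let $\ell_i$ list the generators occurring in $a_1\cdots a_i$, the most recently used first. Put
$$z_i=b(\ell_{i-1})+p(a_i)-a_ib(\ell_i).$$
These chains range over a finite set, and they telescope:
$$\sum_i a_1\cdots a_{i-1}z_i=p(w)-w\,b(\ell_q).\tag{4}$$

Suppose the generator of $a_i$ already occurs in $\ell_{i-1}$, at position $j$. Moving it to the front does not change the sets $S_t$ for $t\ge j$, and $a_i$ fixes $\beta(S_{t-1},S_t)$ for $t>j$. Those terms therefore cancel in $z_i$. So $z_i$ is a cycle in the Cayley graph of $Q_{S_j}$, and it depends only on $a_i$ and the first $j$ entries of $\ell_{i-1}$.

Choose a filling $\omega_i\in D_2(S_j)$ of $z_i$ that depends only on these data. At the first occurrence of each generator, put $\omega_i=0$. Define
$$\eta_0(w)=\sum_i a_1\cdots a_{i-1}\omega_i.$$
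There are at most $|V|$ first occurrences, so (4) gives $\partial\eta_0(w)\approx p(w)$.

Suppose $ww'$ is reduced as written. A letter of $w'$ whose generator has already occurred in $w'$ receives the same filling in $w'$ as in $ww'$. Hence $\eta_0(ww')\approx\eta_0(w)+w\eta_0(w')$.

Finally, put $\eta(w)=\frac12\big(\eta_0(w)-w\eta_0(w^{-1})\big)$. This keeps both properties and also satisfies $\eta(w^{-1})=-w^{-1}\eta(w)$. For a general product, write $w=uy$ and $w'=y^{-1}u'$, with these words and $uu'$ reduced. The contributions of $y$ cancel, which proves the second relation. ∎

**Proof of Proposition 6.** Define $u_0:\mathrm{Bar}\to D$ by $u_0[\,]=1$, $u_0[w]=p(w)$, and zero in higher degrees. The map $\bar u_0s$ lifts to an equivariant, augmentation-preserving chain map from the free resolution $C(A)$ to the resolution $C(\mathcal S(A))$. So it is homotopic to the canonical map.

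Regard $\eta$ as a local homotopy that is nonzero only in degree one, and put $u_1=u_0-\partial\eta-\eta\partial$. Then
$$u_1[w]=p(w)-\partial\eta(w),\qquad u_1[w|w']=\eta(ww')-\eta(w)-w\eta(w'),$$
and $u_1$ vanishes in higher degrees. By Lemma 10, $u_1$ takes finitely many values on bars. Since $Q$ is finite, $\bar u_1$ takes finitely many values on the translates of basis elements in each degree.

By Lemma 9, $\Phi=\bar u_1s$ takes finitely many values on the simplices of each dimension. By Lemma 8, it is homotopic to $\bar u_0s$. All these maps and homotopies are equivariant, so they descend to $C(A)_\Gamma$. This proves Proposition 6, and with it Theorem C. ∎
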